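\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\jz}{\langle z\rangle}

\begin{document}
\title{A continuum of pinch-off laws for inviscid capillary jets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study axisymmetric irrotational jets governed by the three-dimensional free boundary Euler equations with surface tension. For every $\nu\in(\frac23,\frac45]$ we construct unforced solutions, of any prescribed Sobolev regularity, whose minimal radius vanishes like $(T-t)^\nu$. They are asymptotic to the slender similarity solutions of Ting and Keller. In particular, inviscid pinch-off need not obey the $\frac23$ law.
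\end{abstract}

\section{Introduction}
Three effects compete when a jet of ideal liquid breaks:
\begin{itemize}
\item Capillary instability,
\item Stretching,
\item Dispersion.
\end{itemize}
Surface tension amplifies disturbances longer than the circumference of the jet, and so creates necks. The liquid expelled from a neck stretches it. Disturbances shorter than the circumference travel as capillary waves, with a speed that is unbounded at high frequency. All three effects are present in the equations for an axisymmetric jet $\{r<h(z,t)\}$ of unit density and surface tension:
\begin{equation}\label{Euler}
\left\{\begin{array}{ll}
\pd_tu+u\cdot\nabla u+\nabla p=0,\quad u=\nabla\phi,\quad\Delta\phi=0,& r<h,\\[3pt]
h_t+u^zh_z=u^r,\quad p=\dfrac1{h(1+h_z^2)^{1/2}}-\dfrac{h_{zz}}{(1+h_z^2)^{3/2}},& r=h.
\end{array}\right.
\end{equation}
The scaling of \eqref{Euler} suggests that a neck closes like $(T-t)^{2/3}$; see Keller and Miksis \cite{KM}. The computations of Chen and Steen \cite{CS} and of Day, Hinch and Lister \cite{DHL} show this law, with a conical final shape.

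For jets of small slope, Ting and Keller \cite{TK} studied the model
\begin{equation}\label{slender}
h_t+Vh_z+\tfrac12hV_z=0,\qquad V_t+VV_z+(1/h)_z=0.
\end{equation}
It has a second scaling symmetry, and hence a family of similarity solutions with $h\sim(T-t)^\nu$. When $\nu>\frac23$ their slope tends to zero at the singularity, so they are formally consistent with \eqref{Euler}. Related breakup mechanisms were described by Fontelos and Vel\'azquez \cite{FV}. However, \eqref{slender} is elliptic in space-time, and Eggers \cite{Eg} found that it develops gradient singularities before the radius vanishes. In \eqref{Euler}, disturbances of such a neck can be amplified by $\exp(c(T-t)^{1-3\nu/2})$, which exceeds the accuracy of any expansion in powers of $T-t$. To our knowledge it has remained open whether these slender solutions describe actual Euler flows.

Local well-posedness of \eqref{Euler} in Sobolev spaces is due to Huang and Karakhanyan \cite{HK}, and to Yang \cite{Y} without symmetry. Shao and Yang \cite{SY} studied the invariant structures near the cylinder. The splash singularities of \cite{CCFGG,CoS} and the cavity collapse of Luo and Yang \cite{LY} are of a different kind: there it is the region outside the liquid that closes. Our goal is to show that an interval of Ting--Keller exponents occurs in \eqref{Euler}.

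\subsection*{Main Theorem}
Let $\beta=1-\nu/2$. The functions $h=(T-t)^\nu H(y)$ and $V=(T-t)^{\beta-1}U(y)$, with $y=z/(T-t)^\beta$, solve \eqref{slender} if $G=1/H$ and $X=\beta y+U$ satisfy
\begin{equation}\label{profile}
(1-\beta)U+XU'+G'=0,\qquad 2(1-\beta)G+XG'-\tfrac12GU'=0.
\end{equation}
We take $U(0)=0$ and $G(0)=1$. We write $\psi$ for the trace of $\phi$ on the surface.

\begin{theorem}\label{main}
Let $\frac23<\nu\le\frac45$ and $k\in\mathbb N$. There are $T,A_*>0$ and a classical solution of \eqref{Euler} on $[0,T)$, with $h>0$ and $h-1,\psi\in C([0,T);H^k(\RR))$, such that
\[
h(z,t)=(1+o(1))\,A_*(T-t)^\nu H\Big(\frac{A_*^{1/2}z}{(T-t)^\beta}\Big)\qquad\text{as }(z,t)\to(0,T).
\]
Outside every neighborhood of $z=0$, the radius stays bounded below and $h-1,\psi_z$ stay bounded in $H^k$. In particular,
\[
\min_zh(z,t)=(A_*+o(1))(T-t)^\nu .
\]
\end{theorem}

\begin{remark}
The final shape is a double cusp: $h(z,T)\sim c|z|^{2\nu/(2-\nu)}$ with $c>0$.
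\end{remark}

\begin{remark}
We make no claim of stability, and we expect these solutions to be unstable. The theorem is therefore compatible with the $\frac23$ law being generic. The solution depends on $k$. The restriction $\nu\le\frac45$ is used only to bound $HU^2$ in Lemma \ref{lem:profile}.
\end{remark}

\subsection*{Organization of the paper}
In Section \ref{sec:profile} we build an approximate solution and state the solvability of the linearized equation, Proposition \ref{prop:linear}. We never solve an initial value problem. Instead we use that capillary waves outrun the liquid, so that they can be solved for outward in $z$, starting from the neck. Section \ref{sec:coer} turns this into a coercivity estimate. Its multiplier is of the local smoothing type introduced by Kato \cite{K}. It carries a weight that is singular at the blow-up point, a device used in \cite{EGM,CHH} to make linearized operators coercive. Section \ref{sec:energy} gives higher derivatives and decay. Section \ref{sec:linear} removes the auxiliary terms used for coercivity, and Section \ref{sec:proof} concludes by a Nash--Moser iteration.

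\section{The profile and the linearized operator}\label{sec:profile}
From now on the singular time is $t=0$. Put $\gamma=1/\beta\in(\frac32,\frac53]$. We call $f$ \emph{homogeneous of degree $d$} if $f(\lambda z,\lambda^\gamma t)=\lambda^df(z,t)$.

\begin{lemma}\label{lem:profile}
The solution of \eqref{profile} is global, $U$ is odd, $H$ is even and increasing for $y>0$, and $HU^2<\frac52$. The corresponding $h,V$ extend smoothly to $\{t\le0\}\setminus\{0\}$, with $h>0$.
\end{lemma}

\begin{proof}
Solving for the derivatives gives
\[
U'=(1-\beta)\frac{2G-XU}{X^2+G/2},\qquad G'=-(1-\beta)G\,\frac{2X+U/2}{X^2+G/2}.
\]
For $y>0$ we get $U>0$, $U'\le4(1-\beta)$ and $G'<0<G$, so the solution is global. Set $M=U^2/G$, $Y=X/U$, $d=\beta/(1-\beta)\ge\frac32$ and $Y_0=1+d/4$. Then
\[
M'=\frac{(1-\beta)U(4+M/2)}{X^2+G/2}>0,\qquad
\Big(4+\frac M2\Big)\frac{dY}{dM}=(d+1)Y^2-Y-\frac{2(Y-Y_0)}M .
\]
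Here $Y$ is smooth in $M$ and equals $Y_0$ at $M=0$. For $\underline Y=Y_0/(1-\frac25M)$, the right side of the last equation minus its left side is
\[
\frac{\underline Y^2}{Y_0}\Big[(d+1)Y_0-\frac95\Big(1-\frac{2M}5\Big)-\frac25\Big(4+\frac M2\Big)\Big]\ge\frac{\underline Y^2}{Y_0}\Big(\frac{55}{16}-\frac{17}5\Big)>0.
\]
Comparing slopes at $M=0$ and at a first contact point gives $Y>\underline Y$. Since $Y$ is finite, $M<\frac52$.

Thus $U$ is bounded and $yG'/G=2-2\gamma+O(1/y)$. Hence $y^{2\gamma-2}G$ has a positive limit. Since $M$ converges, so does $y^{\gamma-1}U$. As functions of $y^{-\gamma}=-t/z^\gamma$, these two quantities satisfy an ODE that is regular at $0$, because \eqref{slender} is solved for the time derivatives. This gives the smooth extension.
\end{proof}

\subsection{A scalar equation}
Let $\eps>0$ be small. We rescale so that the physical radius is $\eps h$ and the physical time is $\eps^{1/2}t$. Given $h$ and $Q$, let $\Psi$ solve
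\begin{equation}\label{stream}
\pd_r(r^{-1}\Psi_r)+\eps^2r^{-1}\Psi_{zz}=0,\qquad\Psi|_{r=0}=0,\quad\Psi|_{r=h}=Q.
\end{equation}
The rescaled velocity is $(-\Psi_z,\Psi_r)/2r$. Call its surface value $(B,V)$, and put $\Lambda Q=V+\eps^2h_zB=\psi_z$. The operator $\Lambda=\Lambda(h)$ is symmetric and positive; it is estimated in the Appendix.

The kinematic condition reads $(h^2)_t+Q_z=0$. We solve it by writing $h^2=m_z$ and $Q=-m_t$. By Bernoulli's law, \eqref{Euler} becomes
\begin{equation}\label{Phi}
\Phi(m):=\pd_t(\Lambda Q)+\pd_z\Big(\frac{V^2-\eps^2B^2}2+\eps^2h_zBV+\frac1{hS}-\frac{\eps^2h_{zz}}{S^3}\Big)=0,
\end{equation}
where $S=(1+\eps^2h_z^2)^{1/2}$, $V=S^{-2}(\Lambda Q-\eps^2h_zh_t)$ and $B=h_t+Vh_z$. At $\eps=0$ we have $\Lambda=h^{-2}$ and recover \eqref{slender}.

Fix a function $\vr\approx\min(1,|z|+|t|^\beta)$ that is even in $z$ and smooth off the origin. We take it homogeneous of degree one near the origin, and equal to $1$ for $|z|+|t|\ge\frac12$. Define
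\[
\sigma=\eps\vr^{2\gamma-3},\qquad\ell=\sigma\vr,\qquad\theta=\sigma\vr^\gamma,\qquad P=\vr^{6-6\gamma}.
\]
These are the local sizes of the slope, the physical radius, the capillary time and $h^{-3}$. Note that $\sigma\lesssim\eps$. From now on
\[
\nabla=(\pd_z,\vr^{\gamma-1}\pd_t),\qquad\pd^\iota=\pd_t^i\pd_z^j,\qquad Z^\iota=\theta^i\ell^j\pd^\iota\quad\text{for }\iota=(i,j).
\]
On a strip $\Omega=\RR\times[-T_0,0)$ we set
\[
|m|_j=\sup_\Omega\sum_{|\iota|\le j}\jz^2\vr^{4-4\gamma}|(\vr\nabla)^\iota\nabla m|.
\]

\begin{lemma}\label{lem:approx}
There are $T_0\in(0,\frac12)$ and an odd function $m^0$ on $\Omega$, independent of $\eps$, with the following properties. The functions $h^0=(m^0_z)^{1/2}$ and $V^0=-m^0_t/m^0_z$ equal the similarity solution for $|z|\le1$ and $(1,0)$ for $|z|\ge3$. Also $h^0\approx\vr^{2\gamma-2}$ and $h^0(V^0)^2\le2.55$.

For each $n$ there is an odd $m^a=m^0+\sum_{i=1}^n\eps^{2i}m^i$, where $m^i$ is supported in $|z|\le3$ and is homogeneous of degree $4\gamma-3+i(4\gamma-6)$ for $|z|\le1$, such that for small $\eps$
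\[
\Phi(m^a)=R_1+R_2,\qquad|(\vr\nabla)^\iota R_2|\le C_{n,\iota}\,\sigma^{2n}\vr^{1-2\gamma}\jz^{-3}.
\]
Here $R_1$ is supported in $1\le|z|\le3$ and vanishes to infinite order at $t=0$, uniformly in $\eps$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:DN}(b), $\Phi$ has an expansion $\sum\eps^{2i}\Phi_i$ in differential operators. Start from $\int_0^zh^2$, with $h$ the similarity solution. By scaling, the equation at order $\eps^{2i}$ is $\Phi_0'm^i=f_i$, where $f_i$ is odd, homogeneous and determined by the earlier terms. The operator $\Phi_0'$ is elliptic. On homogeneous functions it is therefore a linear ODE without singular points on a closed half circle. This gives odd homogeneous solutions, smooth on $\{t\le0\}\setminus\{0\}$.

Now modify their Cauchy data at $t=0$. At leading order, cut off $Q$ in $\frac32\le|z|\le2$, and then join $h$ to $1$ in $2\le|z|\le3$. This preserves $hV^2\le\frac52$. For $i\ge1$, cut off both data in $\frac32\le|z|\le2$. The equations determine the Taylor series in $t$ for $|z|\ge1$. Realize these series by Borel's lemma. Patch with the homogeneous solutions in $1\le|z|\le\frac32$, where the series agree, and take $T_0$ small. The errors in the first $n+1$ equations form $R_1$, and the remainder of the expansion is $R_2$.
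\end{proof}

\subsection{Linearization}
Let $D=\pd_t+V\pd_z$ and $D^*=-\pd_t-\pd_z(V\,\cdot)$. For any $m$, not necessarily a solution,
\begin{equation}\label{L}
\LL v:=\Phi'(m)v=D^*\Lambda Dv-(cv_z)_z-(bv_{zz})_{zz},
\end{equation}
\[
b=\frac{\eps^2}{2hS^3},\qquad c=\frac1{2h^3S}-\frac{\eps^2}{2h}\Big(DB+\Big(\frac{h_z}{hS^3}\Big)_z\Big).
\]
This is the usual good unknown computation; compare \cite{La}. The variation of $h$ is $\xi=v_z/2h$. The variation of $\Psi$ at a fixed point has boundary value $-v_t-\xi\Psi_r=-Dv$. Hence the trace $\dot\phi$ of the variation of $\phi$ satisfies $\dot\phi_z=-\Lambda Dv$. The surface value of $\phi_t+\frac12|u|^2$ varies by $D\dot\phi+\eps^2(DB)\xi$. The curvature varies by $-\xi/(h^2S)-\eps^2h^{-1}(hS^{-3}\xi_z)_z$. Adding these and differentiating in $z$ gives \eqref{L}.

Below, $\mu$ is an absolute integer, which we may increase finitely many times. Let $m=m^0+m'$, with $|m'|_\mu\le\delta$ small. By Lemma \ref{lem:DN}, each of the functions
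\[
f=\vr^{2-2\gamma}(h-h^0),\quad\vr^{\gamma-1}(V-V^0),\quad P^{-1}\Big(c-\frac1{2(h^0)^3}\Big),\quad\frac1{P\ell^2}\Big(b-\frac{\eps^2}{2h^0}\Big)
\]
satisfies
\begin{equation}\label{coef}
|(\vr\nabla)^\iota f|\lesssim\jz^{-2}(\eps+|m'|_{|\iota|+\mu}),\qquad|(\vr\nabla)^\iota f|\lesssim\jz^{-2}(\eps+\delta)\quad\text{if }|\iota|\le6.
\end{equation}
For a large number $N$ define
\[
[f]_j=\sum_{|\iota|\le j}\|\vr^{-N}\jz^2Z^\iota f\|_{L^2(\Omega)},\qquad
\|v\|_j=\sum_{|\iota|\le j}\|\vr^{5-6\gamma-N}\jz^2Z^\iota\nabla v\|_{L^2(\Omega)}.
\]

\begin{proposition}\label{prop:linear}
For each $s$ there are arbitrarily large $N$, and $\delta,C>0$, such that the following holds for small $\eps$. Let $m'$ be smooth, with $|m'|_\mu\le\delta$ and $|m'|_{s+2\mu}<\infty$, and let $[f]_{s+\mu}<\infty$. Then $\LL v=f$ has a solution on $\Omega$ with
\[
\|v\|_j\le\eps^{-C}\big([f]_{j+\mu}+|m'|_{j+\mu}[f]_\mu\big),\qquad0\le j\le s.
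\]
\end{proposition}

\section{Coercivity}\label{sec:coer}
Fix $s$. We will choose a small $\delta_0$, then a large $K$, then a large $A$, and finally $\delta$ and $\eps$. Implicit constants and $C$ do not depend on $K,A,\delta,\eps$. Constants $C_K$ may depend on $K$ and $A$.

We work on the cylinder $\mathcal C=\RR\times(\RR/2\mathbb Z)$, which contains $\Omega$. Extend $h^0>0$ and $V^0$ smoothly to $\mathcal C\setminus\{0\}$, keeping them homogeneous near the origin and equal to $(1,0)$ for $|z|\ge3$. Extend the four functions in \eqref{coef} with the same bounds. Then \eqref{stream} and \eqref{L} define $\LL$ on $\mathcal C$. The extended coefficients need not solve any equation.

We first treat sources lying to the right of the neck. For these we use
\begin{equation}\label{Lplus}
\LL_+v=\LL v-(2ab\,v_{zz})_z+A^2P\vr^{-2}\chi_Rv+\tilde\zeta v_z.
\end{equation}
The three added coefficients are as follows.
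\begin{itemize}
\item The absorption is $a=C_0K\vr^{-1}a_1$, with $C_0=C_0(\delta_0)$ large. The cutoff $a_1$ has bounded $\vr\nabla$ derivatives. It equals $1$ where $z\le-\delta_0\vr/2$ or $h^0(V^0)^2\ge2.6$. It vanishes for $z\ge4$ and on $\Omega\cap\{z\ge-\delta_0\vr/4\}$.
\item In the mass term, $\chi_R(z)$ decreases from $1$ to $0$ on $[R,R+1]$. Here $R$ is a large absolute constant.
\item $\tilde\zeta=\zeta(t)\chi(z)$, where $\chi$ increases from $0$ to $1$ on $[5,6]$. The function $\zeta\ge0$ is a nonzero standard bump, supported off $[-T_0,0]$. It satisfies $|\zeta^{(i)}|\le C_{i,p}\zeta^{1-p}$ for all $p\in(0,1]$.
\end{itemize}

In this section and the next we also smooth out the origin. On $\{\vr<\vr_0\}$ we modify $\vr$ and the coefficients so that they are smooth, $\vr\approx\vr_0$, and
\[
h\approx\vr^{2\gamma-2},\qquad|V|\lesssim\vr^{1-\gamma},\qquad c\approx P,\qquad b\approx P\ell^2,
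\]
with the corresponding derivative bounds. We make $a_1=1$ there, changing it only on $\{\vr<2\vr_0\}$. No estimate will depend on $\vr_0$, which is sent to zero in Section \ref{sec:linear}.

To define the weight, fix smooth functions as follows. The function $\bar z(z)$ is odd and nondecreasing, equals $z$ on $[-4,4]$, and is constant for $z\ge5$. The function $\varphi(y)$ equals $y+\delta_0$ for $y\ge-\delta_0/2$ and lies in $[\delta_0/4,\delta_0/2]$ otherwise. The function $\varpi(z)$ has $\varpi'<0$, and equals $e^{-2z}$ for $z\le0$ and $1/z$ for $z\ge6$. The function $z_+$ is nondecreasing, and equals $1$ for $z\le5$ and $z$ for $z\ge6$. For $\iota=(i,j)$, $|\iota|\le s$, and $0\le\eta\le1/R$, put
\[
\omega_\iota=\big(\vr\,\varphi(\bar z/\vr)\big)^{-K}\,\varpi\,\theta^{2i}\ell^{2j}\,z_+^{-2i/s}e^{-\eta z}.
\]
The parameter $\eta$ is needed only for the existence proof.

Let $\Gamma$ be smooth, equal to $K/\vr$ for $z\le3$ and to $1/z$ for $z\ge4$, with $\frac14\le\Gamma\le K$ in between. If $\eps,\delta\le1/K$, then \eqref{coef} gives
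\begin{equation}\label{slowcoef}
\frac{|\nabla h|}h+\vr^{\gamma-1}|\nabla V|+\frac{|\nabla b|}b+\frac{|\nabla c|}c\lesssim\frac{\Gamma}{Kz_+}.
\end{equation}
The same bound holds after three more $\vr\nabla$ derivatives. Finally, set
\[
|v|_X^2=|\nabla v|^2+\ell^2v_{zz}^2+(\vr z_+)^{-2}v^2 .
\]

\begin{proposition}\label{prop:coer}
Let $\omega=\omega_\iota$, $\kappa=-\omega_z/\omega$ and $q=\frac54\kappa+a$. For $v\in C_c^\infty(\mathcal C)$,
\[
\int_{\mathcal C}\LL_+v\;\omega(v_z+qv)\gtrsim\int_{\mathcal C}\omega\Big(\Gamma P|v|_X^2+(\Gamma P+\tilde\zeta)(v_z^2+q^2v^2)\Big)+\int_{z\ge6}\omega\kappa^2v^2.
\]
\end{proposition}

\begin{proof}
Let $g=Dv$. Let $F$ solve \eqref{stream} with boundary value $g$, and regard it as a function of $y=r/h$ and $z$. For any $F_1$ of finite energy vanishing at $y=0$,
\begin{equation}\label{form}
\int(\Lambda g)F_1|_{y=1}\,dz=\iint\big(h^{-2}F_y\,\pd_yF_1+\eps^2\tilde\pd F\,\tilde\pd F_1\big)\frac{dy}{2y}\,dz,\qquad\tilde\pd=\pd_z-\frac{yh_z}h\pd_y .
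\end{equation}
Put
\[
k_1=\int_0^1\frac{F_y^2}{h^2}\frac{dy}{2y},\qquad k_2=\int_0^1\eps^2F_z^2\,\frac{dy}{2y},\qquad E=k_1+k_2+cv_z^2+bv_{zz}^2.
\]
Since $F^2\le y^2h^2k_1$, we have $E\gtrsim P(|\nabla v|^2+\ell^2v_{zz}^2)$. Next,
\[
D\big(\omega(v_z+qv)\big)=\omega(g_z+qg)+\mathfrak r,\qquad\mathfrak r=(D\omega-\omega V_z)v_z+D(\omega q)v.
\]
We use \eqref{form} with $F_1=\omega(F_z+qF)+y^2\mathfrak r$ and integrate by parts in $z$. The multiplier $\omega v_z$ produces the four terms of $E$ with coefficients $\omega\kappa(\frac12,-\frac12,-\frac12,\frac32)$. The multiplier $\omega qv$ produces them with coefficients $\omega q(1,1,1,-1)$. The absorption adds $2\omega abv_{zz}^2$. Applying Cauchy--Schwarz in $y$ to the term $y^2\mathfrak r$, we find that the first two terms of \eqref{Lplus} contribute at least
\begin{equation}\label{mainform}
\int\omega\Big[\kappa\Big(\frac74k_1+\frac34k_2+\frac34cv_z^2+\frac14bv_{zz}^2\Big)+aE
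-\frac{|D\omega|}{\omega}\Big(\frac{k_1^{1/2}|v_z|}h+\frac{\eps k_2^{1/2}|v_{zz}|}{\sqrt8}\Big)-\mathrm{Err}\Big].
\end{equation}
The errors in which a derivative falls on a coefficient are $O(K^{-1}\Gamma E)$, by \eqref{slowcoef}. The others contain a higher derivative of $\omega$, a derivative of $\omega q$, a product $a\kappa$ or $aq$, or the difference $\tilde\pd-\pd_z$. Each has either an extra factor $\sigma$ or an undifferentiated $v$. Thus
\begin{equation}\label{err}
\mathrm{Err}\le\frac CK\Gamma E+\begin{cases}C_K\Gamma\big(\eps E+\vr^{-1}|v|(PE)^{1/2}\big),&z\le6,\\ C\kappa\big(\eps E+\kappa|v|E^{1/2}\big),&z\ge6.\end{cases}
\end{equation}

Suppose that $a_1<1$ and $z\le4$. Then the first factor of $\omega$ is $(z+\delta_0\vr)^{-K}$. For large $K$ this gives $\kappa\gtrsim K/\vr$ and $|\omega_t|\le C'\delta_0\vr^{1-\gamma}\kappa\omega$, with $C'$ independent of $\delta_0$. For $z\ge4$ we have $\omega_t=0$ and $\kappa\gtrsim1/z$. Choosing $\delta_0$ small, we get
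\[
h|D\omega|^2\le2.62\,\kappa^2\omega^2\qquad\text{wherever }a_1<1 .
\]
There $c$ and $b$ equal $1/(2h^3)$ and $\eps^2/(2h)$, up to factors $1+O(\eps+\delta)$. So \eqref{mainform} contains two binary quadratic forms. The form in $(k_1^{1/2},|v_z|)$ is positive definite if $h|D\omega|^2<\frac{21}8\kappa^2\omega^2$. The form in $(k_2^{1/2},|v_{zz}|)$ is positive definite if $h|D\omega|^2<3\kappa^2\omega^2$. Both conditions hold.

Where $a_1=1$ we have $|\nabla\omega|\le C(\delta_0)K\omega/\vr$, and $aE$ dominates once $C_0$ is large. Hence, apart from $\mathrm{Err}$, the bracket in \eqref{mainform} is $\gtrsim qE$ everywhere. Moreover $q\gtrsim\Gamma$ and $q+\kappa/2\gtrsim q$.

Since $\chi_R'\le0$, the mass term contributes at least a constant times $\int\omega qA^2P\vr^{-2}\chi_Rv^2$. The last term of \eqref{Lplus} contributes
\[
\int\omega\tilde\zeta v_z^2-\frac12\int(\omega\tilde\zeta q)_zv^2 .
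\]
For $z\ge6$ the second integrand, with its sign, is $\frac58\zeta\omega_{zz}v^2\ge\frac58\zeta\omega\kappa^2v^2$.

It remains to absorb the undifferentiated $v$. For $z\le R$ the mass term does this when $A$ is large. For $z\ge R$, \eqref{err} leaves $C\omega\kappa^3v^2$, and $\kappa\le4/R$. The Poincar\'e inequality $\int v^2dt\lesssim\int(v_t^2+\zeta v^2)dt$ shows that the positive terms control $\omega\kappa^2v^2$ there. Taking $R$ large finishes the proof.
\end{proof}

\section{Energy Estimates}\label{sec:energy}
Let $W^2=(|\bar z|+\delta_0\vr)^{-K}\vr P^{-1}\jz^4$. Up to constants depending on $K$,
\[
W\approx\vr^{-N}\jz^2,\qquad N=(K+5-6\gamma)/2 .
\]
Define
\begin{align*}
\EE_j(v)^2&=\sum_{|\iota|\le j}\int\omega_\iota\big(\Gamma P|\pd^\iota v|_X^2+\tilde\zeta|\pd^\iota v_z|^2\big),\\
\NN_j(f)&=\sum_{|\iota|\le j}\inf\big\{\|Wf_0\|_{L^2}+\|Wf_1\|_{L^2}:\ Z^\iota f=f_0+\ell\pd_zf_1\big\}.
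\end{align*}
We abbreviate $M_j=1+|m'|_{j+\mu}$.

\begin{proposition}\label{prop:wave}
Let $f$ be supported in $\{z\ge-\vr/K\}$, with $\NN_s(f)<\infty$. There is a solution of $\LL_+v=f$ such that, with $\eta=0$,
\begin{equation}\label{tame}
\EE_0(v)\le C\NN_0(f),\qquad\EE_j(v)\le C\NN_j(f)+C_KM_j\NN_0(f)\quad(1\le j\le s).
\end{equation}
\end{proposition}

\begin{proof}
\emph{A priori estimate.} Suppose that $\LL_+w=f_0+\ell\pd_zf_1$. Proposition \ref{prop:coer} and one integration by parts give
\begin{equation}\label{base}
\int\omega_\iota\big(\Gamma P|w|_X^2+\tilde\zeta w_z^2\big)\lesssim\int\omega_\iota\Big(\frac{f_0^2}{\Gamma P+\tilde\zeta}+\frac{f_1^2}{\Gamma P}\Big).
\end{equation}
Apply this to $w=\pd^\iota v$ for all $|\iota|\le j$. On the support of $f$ we have $\omega_0/(\Gamma P)\lesssim W^2$, because $(\delta_0+1/K)^K\lesssim(\delta_0-1/K)^K$. So $\pd^\iota f$ contributes $C\NN_j(f)^2$.

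The commutator with $\LL$ is a sum of terms $\LL^{(\iota')}\pd^{\iota-\iota'}v$ with $\iota'\ne0$. Here $\LL^{(\iota')}$ is obtained by differentiating $V,b,c$ and $\Lambda(h)$. By Lemma \ref{lem:DN}(a), $h^2\Lambda$ and its derivatives map weighted $L^2$ to functions of the form $f_0+\ell\pd_zf_1$. Consequently $\LL w$ has this form, with $f_0,f_1$ bounded in weighted $L^2$ by
\[
\frac P\ell\big(|w|_X+\ell|w_z|_X+\theta|w_t|_X\big).
\]
If $|\iota'|=1$, the ratio of the weights and \eqref{slowcoef} supply an extra factor $C\ell\Gamma/(Kz_+)$. The factor $1/z_+$ pays for replacing one $z$ derivative by a $t$ derivative in $\omega_\iota$. These terms therefore contribute $CK^{-2}\EE_j(v)^2$ to \eqref{base}, and are absorbed. If $|\iota'|=i+1\ge2$, the same argument with \eqref{coef} gives $C_KM_i^2\EE_{j-i}(v)^2$.

The commutators with the absorption and the mass contribute $C_K\EE_{j-1}(v)^2$. So do the terms in which $\pd_z$ falls on $\tilde\zeta$. For time derivatives of $\tilde\zeta$ we use
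\[
|\pd_t^i\tilde\zeta|\lesssim(\tilde\zeta+\Gamma)z_+^{1/s}.
\]
The factor $z_+^{-2i/s}$ in $\omega_\iota$ then gives the same bound. Altogether,
\[
\EE_j(v)\le C\NN_j(f)+C_K\sum_{i=1}^jM_i\,\EE_{j-i}(v).
\]
Interpolation gives $M_iM_{i'}\lesssim M_{i+i'}$ and $M_i\NN_{j-i}\le C_K\NN_j^{1-i/j}(M_j\NN_0)^{i/j}$. Induction and Young's inequality now yield \eqref{tame}, uniformly in $\eta$.

\emph{Existence.} By density we may take $f\in C_c^\infty$. Fix $\eta>0$ and $\vr_0>0$; constants in this step may depend on all parameters. Then $q+\kappa/2$ is bounded below, and Proposition \ref{prop:coer} controls $\int\omega v^2$. For $\mathcal R=\pd_t^4+\pd_z^5$, integration by parts and interpolation give
\[
\int\mathcal Rv\;\omega(v_z+qv)\ge c_1\int\omega(v_{tt}^2+v_{zzz}^2)-C_1\int\omega v^2 .
\]
Hence, for small $\eta'>0$, the operators $\LL_++\eta'\mathcal R+\lambda$ are bounded below in $L^2(\omega_0)$, uniformly in $\lambda\ge0$.

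The operator $\mathcal R$ controls $\pd_t^4$ and $\pd_z^5$. Relative to it, $\LL_+$ and the terms created by conjugation with $\omega_0^{1/2}$ are of lower order. So $\LL_++\eta'\mathcal R+\lambda$ is invertible for large $\lambda$, and by the method of continuity for $\lambda=0$. Difference quotients show that all derivatives of the solution lie in $L^2(\omega_0)$. Since $\mathcal R$ commutes with $\pd^\iota$, the a priori estimate holds uniformly for small $\eta'$. We let $\eta'\to0$, and then $\eta\to0$, along weakly convergent subsequences.
\end{proof}

The energy $\EE_j$ allows polynomial growth as $z\to+\infty$. The term $\tilde\zeta v_z$ turns this into decay.

\begin{lemma}\label{lem:decay}
For $j+\mu\le s$, the solution above satisfies
\[
\|v\|_j\le C_K\eps^{-C}\big(\NN_{j+\mu}(f)+M_j\NN_\mu(f)\big).
\]
\end{lemma}

\begin{proof}
For $z\le R+3$ this follows from \eqref{tame}. Let $\LL_\infty$ be the operator \eqref{L} of the cylinder at rest, plus $\zeta(t)\pd_z$. Its Fourier transform in $z$ is
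\[
L(\xi)=-\hat\Lambda(\xi)\pd_t^2+\tfrac12(\xi^2-\eps^2\xi^4)+i\xi\zeta(t),\qquad\hat\Lambda(\xi)=\frac{\eps\xi I_0(\eps\xi)}{2I_1(\eps\xi)}\ge1 .
\]
We claim that, for tempered $w$ and $p\in\{0,2\}$,
\begin{equation}\label{Fourier}
\|\jz^p(w_z,w_t)\|_{H^j(\mathcal C)}\lesssim\|\jz^p\LL_\infty w\|_{H^{j+\mu_0}(\mathcal C)},
\end{equation}
where $\mu_0$ is absolute.

On the time circle we have, uniformly in $\lambda\in\RR$,
\[
\|w\|_{L^2}\lesssim\|\zeta^{1/2}w\|_{L^2}+\|w_{tt}-\lambda w\|_{L^2}.
\]
For $\lambda\ge0$, multiply by $\bar w$ and use the Poincar\'e inequality. For $\lambda<0$, use Duhamel's formula and the fact that the $L^2$ norms of a sinusoid on two fixed intervals are comparable, uniformly in its frequency.

Let $|\xi|\ge1$ and $L(\xi)w=g$. The imaginary part of $\int g\bar w$ gives $|\xi|\int\zeta|w|^2\le|\int g\bar w|$. With $\zeta_\xi=\zeta+\xi^{-2}$, the last two inequalities imply
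\[
\|\zeta_\xi^{1/2}w\|_{L^2}\lesssim|\xi|^{-1}\|\zeta_\xi^{-1/2}g\|_{L^2}.
\]
Since $|\zeta^{(i)}|\lesssim\zeta^{1/2}\le|\xi|\zeta_\xi$, differentiating the equation yields
\[
\|\pd_t^jw\|_{L^2}\lesssim\sum_{i\le j}|\xi|^{1+j-i}\|\pd_t^ig\|_{L^2}.
\]
Thus $L(\xi)^{-1}$ loses one derivative. By $\pd_\xi L^{-1}=-L^{-1}(\pd_\xi L)L^{-1}$, its first two $\xi$ derivatives lose a fixed number of derivatives. All further ones have polynomial bounds.

For $|\xi|\le1$ write $w=w_0/(i\xi)+w_1$, where $w_0\in\mathbb C$ and $w_1$ has mean zero. The map $(w_0,w_1)\mapsto L(\xi)w$ is smooth in $(\xi,\eps)$, including at $\xi=0$. It is Fredholm of index zero. For $\xi\ne0$ it is injective, since a null vector vanishes where $\zeta>0$. For $\xi=0$ it is $\zeta w_0-\pd_t^2w_1$, which is also injective. So $(i\xi,\pd_t)L(\xi)^{-1}$ is smooth on $\RR$, and \eqref{Fourier} follows from Plancherel's theorem.

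Let $\chi_1(z)$ increase from $0$ to $1$ on $[R+2,R+3]$. Then
\[
\LL_\infty(\chi_1v)=\chi_1f+[\LL_+,\chi_1]v+(\LL_\infty-\LL_+)(\chi_1v).
\]
By Lemma \ref{lem:DN}(a),(c) and \eqref{coef}, the last two terms decay faster than $\nabla v$ by a factor $\jz^{-2}$. They obey tame bounds with a fixed loss of derivatives. By \eqref{tame}, $\jz^{-2}\nabla(\chi_1v)\in H^s$. Apply \eqref{Fourier} with $p=0$, and then with $p=2$. Passing between $Z^\iota$ and $\pd^\iota$ in this region costs only powers of $\eps$.
\end{proof}

\section{Proof of Proposition \ref{prop:linear}}\label{sec:linear}
We use Sections \ref{sec:coer} and \ref{sec:energy} with $s+\mu$ in place of $s$. First cut off the source near the origin and let $\vr_0\to0$. The estimates pass to weak limits. The equation passes to the limit on $\Omega$, because $\Lambda$ acts at fixed time and the smoothing affects only times tending to zero. On $\Omega$ we have $\tilde\zeta=0$. It remains to remove the absorption and the mass.

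For the mass we use the long wave operator
\[
\LL_0=D_0^*(h^0)^{-2}D_0-\pd_z\frac1{2(h^0)^3}\pd_z,\qquad D_0=\pd_t+V^0\pd_z .
\]
With the metric $\vr^{-2}dz^2+\vr^{-2\gamma}dt^2$, the manifold $\mathcal C\setminus\{0\}$ has three cylindrical ends. The operator $\vr^2P^{-1}\LL_0$ is elliptic, and translation invariant on each end. By the theorem of Lockhart and McOwen \cite{LM}, such an operator is Fredholm from exponentially weighted $H^2$ to weighted $L^2$, provided the rate on each end avoids a discrete set. We choose $K$, and a rate $p\in(0,1)$ at $z=\pm\infty$, accordingly.

By unique continuation \cite{Ar}, no nonzero solution of the adjoint equation vanishes on $\mathcal C\setminus\overline\Omega$. The range therefore has a complement spanned by finitely many functions in $C_c^\infty(\mathcal C\setminus\overline\Omega)$. Together with local elliptic regularity, this gives for every $g$ a solution of $\LL_0v_0=g$ on $\Omega$ with
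\begin{equation}\label{ell}
\sum_{|\iota|\le j+2}\|\vr^{-N}e^{p|z|}P\vr^{-2}(\vr\nabla)^\iota v_0\|_{L^2}\le C_{K,j}\sum_{|\iota|\le j}\|\vr^{-N}e^{p|z|}(\vr\nabla)^\iota g\|_{L^2}.
\end{equation}

Now let $f$ be given on $\Omega$, and extend it to $\mathcal C$ as in the Appendix. Using a cutoff in $Kz/\vr$, write $f=f_++f_-$, with $f_\pm$ supported in $\{\pm z\ge-\vr/K\}$. For small $\eps$, both operations are bounded in $\NN_j$ independently of $K$. Solve $\LL_+v_+=f_+$, and solve the mirror image problem for $v_-$. On $\Omega$,
\[
\LL(v_++v_-)=f-g_{\rm abs}-g,
\]
where $g_{\rm abs}$ is the sum of the two absorption terms and $g$ is the sum of the two mass terms.

On $\Omega\cap\operatorname{supp}a$ we have $z\le-\delta_0\vr/4$, so
\[
\vr\,\varphi(\bar z/\vr)\le\tfrac35(|\bar z|+\delta_0\vr).
\]
Thus the weight in $\EE_j(v_+)$ is much larger there than the weight in $\NN_j$. Since $a\lesssim K/\vr$ and $b\approx P\ell^2$, estimate \eqref{tame} gives
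\begin{align*}
\NN_0(g_{\rm abs})&\le CK(3/5)^{K/2}\NN_0(f),\\
\NN_j(g_{\rm abs})&\le CK(3/5)^{K/2}\NN_j(f)+C_KM_j\NN_0(f).
\end{align*}
Here and below the norms $\NN_j$ are taken on $\Omega$. We fix $K$ so that $CK(3/5)^{K/2}\le\frac14$.

By \eqref{tame}, $g$ and $\vr\nabla g$ are bounded by $C_K\NN_0(f)$ in $L^2$ with the weight $\vr^{-N}e^{|z|}$. Mollify $g$ at a scale $\vartheta$ in the cylindrical metric, and call the result $g^\flat$. We fix $\vartheta$, independently of $\eps$ and $\delta$, so that
\[
\NN_0(g-g^\flat)\le C_K\vartheta\,\NN_0(f)\le\tfrac18\NN_0(f).
\]
Let $v_0$ solve $\LL_0v_0=g^\flat$ as in \eqref{ell}. Every norm on the left of \eqref{ell} is bounded by a multiple of $\NN_0(f)$. Lemma \ref{lem:DN}(b) and \eqref{coef} then give, for small $\eps$ and $\delta$,
\[
\NN_0((\LL-\LL_0)v_0)\le C_K(\eps+\delta)\NN_0(f)\le\tfrac18\NN_0(f).
\]
For $j\ge1$, both $g^\flat$ and $(\LL-\LL_0)v_0$ are bounded in $\NN_j$ by $C_KM_j\NN_0(f)$. Also $\NN_j(g)\le C_K(\NN_{j-1}(f)+M_j\NN_0(f))$, since $\EE_{j-1}$ controls $j$ derivatives.

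Let $f'=f-\LL(v_++v_-+v_0)$ be the new source. After interpolating $\NN_{j-1}$, we obtain
\[
\NN_0(f')\le\tfrac12\NN_0(f),\qquad\NN_j(f')\le\tfrac12\NN_j(f)+C_KM_j\NN_0(f).
\]
Repeat the construction with $f'$, and so on. The successive sources have $\NN_j$ norms summing to at most $2\NN_j(f)+4C_KM_j\NN_0(f)$. By Lemma \ref{lem:decay} and \eqref{ell}, the corrections sum to a solution of $\LL v=f$. Since $\NN_j(f)\le C_K[f]_j$, it obeys the stated bounds. \qed

\section{Proof of Theorem \ref{main}}\label{sec:proof}
Increase $\mu$ so that $\mu\ge k+10$, and put $s=30\mu$. Take $N$ in Proposition \ref{prop:linear} large compared with $s$. Sobolev embedding on boxes of size $\ell\times\theta$ gives
\begin{equation}\label{embed}
|(\vr\nabla)^\iota\nabla v|\le\eps^{-C}\vr^{N-C_s}\jz^{-2}\|v\|_{|\iota|+2},\qquad|\iota|\le2s,
\end{equation}
where $C_s$ does not depend on $N$.

Consequently, with $\mu$ enlarged by an absolute amount beforehand, there is $M=\eps^{-C}$ such that the following two statements hold when $\|v\|_\mu\le1/M$. First, for smooth $v$, the equation $\Phi'(m^a+v)w=f$ has a solution with
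\begin{equation}\label{NM1}
\|w\|_j\le M\big([f]_{j+\mu}+\|v\|_{j+\mu}[f]_\mu\big),\qquad j\le s.
\end{equation}
Second, for $j\le s-\mu$,
\begin{equation}\label{NM2}
\big[\Phi''(m^a+v)(w,w')\big]_j\le M\big(\|w\|_{j+\mu}\|w'\|_\mu+\|w\|_\mu\|w'\|_{j+\mu}+\|v\|_{j+\mu}\|w\|_\mu\|w'\|_\mu\big).
\end{equation}
Estimate \eqref{NM2} follows from \eqref{Phi}, Lemma \ref{lem:DN}(a), the Leibniz rule and interpolation. By \eqref{embed}, the two factors $w,w'$ supply $\vr^{2N-2C_s}\jz^{-4}$. This absorbs the weight of $[\,\cdot\,]_j$ and all the negative powers of $\vr$ that occur, whose number depends only on $s$.

The exponent in $M$ does not depend on the order $n$ in Lemma \ref{lem:approx}, provided $\eps$ is small depending on $n$. Let $\chi_0\in C_c^\infty(\RR)$ equal $1$ on $[-1,1]$, and put
\[
\mathcal F(v)=\Phi(m^a+v)-(1-\chi_0(t/\eps))R_1,\qquad\lambda_0=M^4,\qquad\lambda_{i+1}=\lambda_i^{3/2}.
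\]
Then $\mathcal F(0)=\chi_0(t/\eps)R_1+R_2$. The first term is $O(\eps^\infty)$ in every norm. The second carries the factor $\sigma^{2n}=\eps^{2n}\vr^{2n(2\gamma-3)}$, and $2\gamma-3>0$. Taking $n$ large and then $\eps$ small, we get $[\mathcal F(0)]_s\le\lambda_0^{-10\mu}$.

We smooth the source and the point of linearization, as in the scheme of Nash and H\"ormander \cite{Ho}. Only \eqref{NM1} and \eqref{NM2} are then needed. Let $S_i=S_{\lambda_i}$ be the smoothing operators of the Appendix. Starting from $v_0=0$, define
\[
f_i=\mathcal F(v_i),\qquad\Phi'(m^a+S_iv_i)w_i=-S_if_i,\qquad v_{i+1}=v_i+w_i.
\]
By symmetry we may replace $w_i$ by its odd part. We claim that
\begin{equation}\label{ind}
[f_i]_\mu\le\lambda_i^{-10\mu},\qquad[f_i]_{s-\mu}+\|v_i\|_s\le\lambda_i^{5\mu},\qquad\|v_i\|_{2\mu}\le\sum_{l<i}\lambda_l^{-7\mu}.
\end{equation}
Assume this for some $i$, and write $\lambda=\lambda_i$. By \eqref{NM1} and the smoothing estimates,
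\[
\|w_i\|_{2\mu}\lesssim M\lambda^{-8\mu},\qquad\|w_i\|_s\lesssim M\lambda^{7\mu},\qquad\|(1-S_i)v_i\|_{2\mu}+[(1-S_i)f_i]_\mu\lesssim\lambda^{-23\mu}.
\]
We have $f_{i+1}=(1-S_i)f_i+\mathcal Q_i$, where
\[
\mathcal Q_i=\int_0^1\big(\Phi'(m^a+v_i+\tau w_i)-\Phi'(m^a+S_iv_i)\big)w_i\,d\tau .
\]
By \eqref{NM2}, $[\mathcal Q_i]_\mu\lesssim M^3\lambda^{-16\mu}$ and $[\mathcal Q_i]_{s-\mu}\lesssim M^3\lambda^{-\mu}$. Since $\lambda\ge M^4$, this proves \eqref{ind} for $i+1$.

Thus $v_i$ converges in $\|\cdot\|_{2\mu}$ to an odd function $v$ with $\mathcal F(v)=0$. So $m=m^a+v$ solves \eqref{Phi} for $-\eps\le t<0$. By \eqref{embed} and Lemma \ref{lem:approx},
\[
h\approx h^0\quad\text{everywhere},\qquad h=h^0\big(1+O(\vr^{4\gamma-6})\big)\quad\text{near the origin}.
\]
The bound on $\|v\|_{2\mu}$ and Lemma \ref{lem:DN} give the stated regularity of $h-1$ and $\psi_z=\Lambda Q$, with an additional weight $\jz^2$. As $\psi_z$ is odd, we can normalize $\psi$ to vanish at both ends, and then $\psi\in H^k$.

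Finally, \eqref{Euler} is invariant when lengths are multiplied by $\eps^{-1}$ and times by $\eps^{-3/2}$. After this scaling the radius is $h$, the axial variable is $z/\eps$, and the time is $t/\eps$. Translating time gives the theorem with $T=1$ and $A_*=\eps^\nu$. \qed

\section{Appendix}
\subsection*{Weighted Elliptic Estimates}
At a fixed time put $x=\int dz/\ell$. In part (a) below, Sobolev and $C^3$ norms refer to $x$. A weight $w$ is \emph{slow} if the first three $x$ derivatives of $\log w$ are sufficiently small. For small $\eps$, every weight in this paper is comparable to a slow weight, with absolute constants.

\begin{lemma}\label{lem:DN}
Let $h\approx\vr^{2\gamma-2}$, let $|(\vr\nabla)^\iota h|\lesssim h$ for $|\iota|\le4$, and let $\eps$ be small.

\emph{(a)} For $p\in\{0,1\}$, $n\ge0$ and slow weights $w_0,\dots,w_n$, the $n$-th derivative of $\Lambda$ with respect to $h$ satisfies
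\[
\|w_0\cdots w_n\,h^2\Lambda^{(n)}(h)[\xi_1,\dots,\xi_n]f\|_{H^{p-1}}\lesssim\|w_0f\|_{H^p}\prod_{i=1}^n\|w_i\xi_i/h\|_{C^3}.
\]

\emph{(b)} There are differential operators $\Lambda_i$, with $\Lambda_0=h^{-2}$, whose coefficients are polynomials in $h^{\pm1}$ and the $z$ derivatives of $h$, with the following property. Each $\vr\nabla$ derivative of
\[
\sigma^{-2n-2}h^2\Big(\Lambda f-\sum_{i\le n}\eps^{2i}\Lambda_if\Big)
\]
is bounded by finitely many $\vr\nabla$ derivatives of $f$, in slowly weighted $L^2$ or $L^\infty$. The constant depends on finitely many such derivatives of $h$, and not on $\eps$.

\emph{(c)} Suppose that $h-1=O(\jz^{-2})$, with derivatives, for $z\ge3$. On functions supported in $z\ge6$, the operator $\Lambda(h)-\Lambda(1)$ and its derivatives in $z,t$ gain a factor $\jz^{-2}$, with a fixed loss of derivatives.
\end{lemma}

\begin{proof}
The function $\Psi/r^2$ solves a Laplace equation in which $r$ is the radial variable of $\RR^4$. In the variables $(y,x)$, and after division by a slow weight, \eqref{form} is therefore a uniformly elliptic form for $F/y^2$ on $B^4\times\RR$. Its coefficients are analytic functions of $h/\vr^{2\gamma-2}$ and of its $x$ derivative. It is coercive on functions with zero boundary values, by the Poincar\'e inequality on $B^4$. It remains coercive after conjugation by a slow weight.

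The Lax--Milgram theorem and $H^2$ regularity give weighted estimates for the inhomogeneous Dirichlet problem. A derivative of $F$ with respect to $h$ solves this problem, with a source formed from the $\xi_i$ and the earlier derivatives. This proves (a) for $p=\frac12$ and $p=\frac32$. Interpolation gives $p=1$, and the symmetry of $\Lambda$ gives $p=0$.

For (b), solve \eqref{stream} in powers of $\eps^2$, starting from $fr^2/h^2$. Each later term is a polynomial in $r^2$ that vanishes at $r=0$ and $r=h$. After $n$ steps the source has relative size $\sigma^{2n+2}$. Apply the weighted Dirichlet estimates to the remainder and to its $\pd_z,\pd_t$ derivatives at fixed $y$. Pointwise bounds follow by using the slow weights $e^{-c\langle x-x_0\rangle}$ and Sobolev embedding.

For (c), let $h_1$ equal $h$ for $z\ge4$ and $1$ for $z\le3$. Part (a), with $\vr$ replaced by $1$, applies along the segment from $1$ to $h_1$ and gives the factor $\jz^{-2}$. The Dirichlet solutions for $h$ and $h_1$ both decay exponentially in $x$ to the left of $z=6$. Cut off their difference in $4\le z\le5$. The result has zero boundary values and a source supported in that interval, so it decays exponentially to the right.
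\end{proof}

The map $(h,f)\mapsto\Lambda(h)f$ commutes with translations. Hence $\pd^\iota(\Lambda f)$ is a sum of terms
\[
\Lambda^{(n)}(h)[\pd^{\iota_1}h,\dots,\pd^{\iota_n}h]\,\pd^{\iota_0}f,\qquad\iota_0+\dots+\iota_n=\iota .
\]
Part (a) bounds these exactly like products. The usual interpolation inequalities then give the tame estimates used above, with a loss of derivatives independent of $\iota$. In \eqref{coef}, part (b) compares the coefficients at $m^0$ with their limits as $\eps\to0$, and part (a) bounds the change from $m^0$ to $m$.

\subsection*{Extension and Smoothing}
For small $\eps$, the functions $\ell,\theta$ and all our weights vary by bounded factors on boxes of size $\ell\times\theta$. After rescaling such a box to unit size, our norms become ordinary Sobolev norms, based on $H^{-1}_z$ in the case of $\NN_j$. This gives the interpolation inequalities. It also shows that a higher order reflection across $t=0$ and $t=-T_0$, cut off at distance $\theta$, is an extension operator with norm independent of $K$.

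Let $\Theta\in C_c^\infty(\RR^2)$ be even in each variable, with small support, integral one, and vanishing moments of orders $1$ to $4s$. After reflecting $f$, set
\[
S_\lambda f(z,t)=\int f\big(z+\ell y_1/\lambda,\ t+\theta y_2/\lambda\big)\Theta(y)\,dy,\qquad\lambda\ge1,
\]
with $\ell,\theta$ evaluated at $(z,t)$. The usual mollifier estimates on each box give, for $0\le i\le j\le2s$,
\[
[S_\lambda f]_j\lesssim\lambda^{j-i}[f]_i,\qquad[(1-S_\lambda)f]_i\lesssim\lambda^{i-j}[f]_j .
\]
Differentiating under the integral gives the same estimates for $\|\cdot\|_j$.

\begin{thebibliography}{99}
\bibitem{Ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, \emph{J. Math. Pures Appl.} 36 (1957).
\bibitem{CCFGG} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, J. G\'omez-Serrano, Finite time singularities for water waves with surface tension, \emph{J. Math. Phys.} 53 (2012).
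\bibitem{CHH} J. Chen, T. Y. Hou, D. Huang, On the finite time blowup of the De Gregorio model for the 3D Euler equations, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{CS} Y.-J. Chen, P. H. Steen, Dynamics of inviscid capillary breakup: collapse and pinchoff of a film bridge, \emph{J. Fluid Mech.} 341 (1997).
\bibitem{CoS} D. Coutand, S. Shkoller, On the finite-time splash and splat singularities for the 3-D free-surface Euler equations, \emph{Comm. Math. Phys.} 325 (2014).
\bibitem{DHL} R. F. Day, E. J. Hinch, J. R. Lister, Self-similar capillary pinchoff of an inviscid fluid, \emph{Phys. Rev. Lett.} 80 (1998).
\bibitem{Eg} J. Eggers, Singularities in droplet pinching with vanishing viscosity, \emph{SIAM J. Appl. Math.} 60 (2000).
\bibitem{EGM} T. M. Elgindi, T.-E. Ghoul, N. Masmoudi, Stable self-similar blow-up for a family of nonlocal transport equations, \emph{Anal. PDE} 14 (2021).
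\bibitem{FV} M. A. Fontelos, J. J. L. Vel\'azquez, On some breakup and singularity formation mechanisms for inviscid liquid jets, \emph{SIAM J. Appl. Math.} 59 (1999).
\bibitem{Ho} L. H\"ormander, The boundary problems of physical geodesy, \emph{Arch. Rational Mech. Anal.} 62 (1976).
\bibitem{HK} Y. Huang, A. Karakhanyan, The well-posedness of cylindrical jets with surface tension, arXiv:2311.13748.
\bibitem{K} T. Kato, On the Cauchy problem for the (generalized) Korteweg--de Vries equation, \emph{Adv. Math. Suppl. Stud.} 8 (1983).
\bibitem{KM} J. B. Keller, M. J. Miksis, Surface tension driven flows, \emph{SIAM J. Appl. Math.} 43 (1983).
\bibitem{La} D. Lannes, Well-posedness of the water-waves equations, \emph{J. Amer. Math. Soc.} 18 (2005).
\bibitem{LM} R. B. Lockhart, R. C. McOwen, Elliptic differential operators on noncompact manifolds, \emph{Ann. Scuola Norm. Sup. Pisa} 12 (1985).
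\bibitem{LY} T. Luo, S. Yang, Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow, arXiv:2610.23605.
\bibitem{SY} C. Shao, H. Yang, Local invariant structures in the dynamics of capillary water jet, arXiv:2602.23064.
\bibitem{TK} L. Ting, J. B. Keller, Slender jets and thin sheets with surface tension, \emph{SIAM J. Appl. Math.} 50 (1990).
\bibitem{Y} H. Yang, Cauchy problem for cylinder-like capillary jets, arXiv:2410.12506.
\end{thebibliography}
\end{document}
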